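\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\ho}{ho}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\arr}{\longrightarrow}
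\newcommand{\dn}{{\downarrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\title{Structured Ring Spectra, Rigidity, and Spectra of Units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article shows that the homotopy category of commutative ring spectra, taken as an ordinary category with no further structure, determines their homotopy theory. The same holds for $E_n$-algebras, $1\le n\le\infty$, in any presentably symmetric monoidal stable $\infty$-category: every equivalence from their homotopy category to that of a complete and cocomplete $\infty$-category lifts to an equivalence of $\infty$-categories. We deduce that a commutative ring spectrum $k$ is determined by the homotopy category of commutative $k$-algebras. We also deduce that there is exactly one equivalence between the homotopy categories of any two models for commutative ring spectra, and that it preserves the spectrum of units $gl_1R$.
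\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are several ways to say what a commutative ring spectrum is. One may use commutative symmetric ring spectra, commutative orthogonal ring spectra, $E_\infty$ ring spectra, or commutative $S$-algebras. These four model categories are connected by Quillen equivalences \cite{EKMM, MMSS, Sch01, MM}, and Lind \cite{Lind} proved that those equivalences respect infinite loop spaces and spectra of units. Each of these theorems concerns particular models and a particular functor between them. Two questions remain. Can a different homotopy theory have the same homotopy category? Can a different comparison of the same models disagree about $gl_1R$? We show that the answer to both questions is no.

The prototype for the first question is Schwede's rigidity theorem \cite{Sch07}. It says that a stable model category is Quillen equivalent to spectra as soon as its homotopy category is equivalent to the stable homotopy category as a triangulated category. The homotopy category of ring spectra has no triangulation, and it is neither additive nor pointed. It turns out that no substitute for this structure is needed.

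\begin{theorem}\label{thm:rings}
Let $\sM$ be a model category whose homotopy category is equivalent, as an ordinary category, to the homotopy category of commutative ring spectra. Then the underlying $\infty$-category of $\sM$ is equivalent to that of commutative ring spectra. If $\sM$ is combinatorial, it is connected to commutative symmetric ring spectra by a chain of Quillen equivalences. The corresponding statements hold for associative ring spectra.
\end{theorem}

Schwede's proof depends on specific information about the stable homotopy groups of spheres, and it does not assert that the given equivalence of homotopy categories is a derived functor. Our proof uses no information about the sphere, and it lifts the given equivalence. It therefore applies over any base. Let $\sV$ be a presentably symmetric monoidal stable $\infty$-category. For example, $\sV$ might consist of spectra, of modules over a commutative ring spectrum, of $E(h)$-local or $K(h)$-local spectra, or of equivariant or motivic spectra. The main result of the paper is the following.

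\begin{theorem}\label{thm:main}
Let $1\le n\le\infty$, let $\sA=\Alg_{E_n}(\sV)$, and let $\sC$ be an $\infty$-category with small limits and colimits.
\begin{itemize}
\item[(i)] Every equivalence of ordinary categories $\Phi\colon\ho\sA\arr\ho\sC$ is isomorphic to $\ho G$ for some equivalence of $\infty$-categories $G\colon\sA\arr\sC$.
\item[(ii)] If $G,G'\colon\sA\arr\sC$ are equivalences, then every natural isomorphism $\ho G\cong\ho G'$ is induced by a natural equivalence $G\simeq G'$, which is unique up to homotopy.
\end{itemize}
\end{theorem}

\noindent This is proved in \S\ref{sec:models}, together with Theorem \ref{thm:rings}.

Earlier uniqueness theorems in stable homotopy theory concern $\sV$ itself. Schwede and Shipley \cite{SS} characterized the model category of spectra. Shipley \cite{Shi} gave a monoidal version, which compares rings and commutative rings once a suitable monoidal model for spectra has been supplied. Roitzheim \cite{Roi} proved rigidity for $E(1)$-local spectra at the prime $2$. Tensor triangulated rigidity is studied in \cite{BRW}, and uniqueness of enhancements of derived categories in \cite{LO, CNS}. In general, however, $\sV$ is not rigid. As proposed by Franke \cite{Fra}, the $E(h)$-local category has an algebraic model when $2p-2>h^2+h$ \cite{PP}, and at larger primes it has a monoidal algebraic model \cite{Bar}. Theorem \ref{thm:main} says that exotic models disappear on passage to algebras. In fact the algebras remember the base.

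\begin{theorem}\label{thm:base}
Let $\sV$ and $\sV'$ be presentably symmetric monoidal stable $\infty$-categories.
\begin{itemize}
\item[(i)] If $\ho\Alg_{E_n}(\sV)$ and $\ho\Alg_{E_m}(\sV')$ are equivalent for some $1\le m,n\le\infty$, then $\sV$ and $\sV'$ are equivalent $\infty$-categories.
\item[(ii)] The groupoid of equivalences $\ho\CAlg(\sV)\arr\ho\CAlg(\sV')$ is equivalent to the fundamental groupoid of the space of symmetric monoidal equivalences $\sV\arr\sV'$.
\item[(iii)] For commutative ring spectra $k$ and $k'$, isomorphism classes of equivalences $\ho\CAlg_k\arr\ho\CAlg_{k'}$ correspond bijectively to homotopy classes of $E_\infty$ equivalences $k\arr k'$.
\end{itemize}
\end{theorem}

\noindent This is proved in \S\ref{sec:units}. For example, when $h\ge1$ there is no prime at which the homotopy category of $E(h)$-local ring spectra is that of the algebras in an $H\bZ$-linear $\sV'$. If $k$ is a Lubin--Tate spectrum, then by the Goerss--Hopkins--Miller theorem \cite{GH} the group of self-equivalences of the ordinary category $\ho\CAlg_k$ is the extended Morava stabilizer group. Taking $k$ to be the sphere answers our second question.

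\begin{theorem}\label{thm:units}
Between the homotopy categories of any two models for commutative ring spectra there is exactly one equivalence, up to unique natural isomorphism. For the four models above, every such equivalence commutes with $\Omega^\infty$, $\mathrm{GL}_1$ and $gl_1$ up to natural isomorphism.
\end{theorem}

The idea behind Theorem \ref{thm:main} is that a coherent diagram of algebras can be stored in a single algebra. Given a diagram $\{A_a\}$ indexed on a poset, we construct an algebra $R$ and a diagram which for $a\le b$ has the form
\[
\xymatrix{
R \ar[r] & R_a \ar[r]\ar[d] & R_b \ar[d]\\
 & A_a \ar[r] & A_b .}
\]
The algebra $R$ is a Rees construction with infinitely many variables for each $a$. The map $R\arr R_a$ changes $R$ only along a locus of infinite codimension, so maps extend uniquely along it, as in Hartogs' theorem. The map $R_a\arr A_a$ divides out an idempotent ideal, as in almost ring theory \cite{GR}. The whole diagram is therefore determined by unique extension properties. Once these are known to hold in $\sC$, the diagram can be rebuilt there from its image in the homotopy category. Since every small $\infty$-category is a localization of a poset, this produces functors into $\sC$.

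To transport the extension properties we must know the higher homotopy groups of certain mapping spaces in $\sC$. The difficulty is that a homotopy pullback is only a weak pullback in the homotopy category, so a pullback formed in $\sC$ could be larger than the one formed in $\sA$. We exclude this for one particular square, and recover the general case by a form of Nakayama's lemma.

\medskip

\emph{Outline.} In \S\ref{sec:loops} we introduce the loop spaces of $\sC$ and state the two results about them that we need. In \S\ref{sec:ext} we establish the unique extension properties, and in \S\ref{sec:rees} we construct the algebra $R$. The main theorem is proved in \S\ref{sec:models} and its consequences are drawn in \S\ref{sec:units}.

The remaining sections prove the results stated in \S\ref{sec:loops} and do not depend on \S\S\ref{sec:ext}--\ref{sec:units}. The Nakayama lemma is in \S\ref{sec:tangent} and the comparison of pullbacks is in \S\ref{sec:pullbacks}. The appendix contains two general lemmas on spaces and diagrams.

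\medskip

\emph{Conventions.} We use the language of \cite{HTT, HA}. Our $\infty$-categories are locally small, subcategories are full, and model categories have all small limits and colimits. We write $[-,-]$ for morphisms in a homotopy category and $\Map^{R/}$ for the space of maps under $R$. An \emph{algebra} is an object of $\sA$. The initial algebra is the unit $\one$ of $\sV$, and $F\colon\sV\arr\sA$ is the free functor. Left modules over an algebra refer to its underlying $E_1$ structure.

If $\Pi$ is a commutative monoid in pointed simplicial sets under the smash product, then $\Sigma^\infty\Pi$ is a commutative ring spectrum, and $B\otimes\Sigma^\infty\Pi$ is an algebra whenever $B$ is. This defines $B[t]$, $B[t^{\pm1}]$ and $B[t]/t^{k+1}$, and the maps between them that send monomials to monomials or to zero. The variables are central in $\pi_0$. The letters $\eps$ and $\delta$ always denote variables of square zero.

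We will quote the following results.
\begin{itemize}
\item[(Q1)] A functor between $\infty$-categories with finite limits is an equivalence if it preserves finite limits and induces an equivalence of homotopy categories \cite[7.6.10]{Cis}, \cite[3.3.5]{NRS}.
\item[(Q2)] For every small $\infty$-category $\sB$ there is a poset $I$ and a functor $I\arr\sB$ that exhibits $\sB$ as the localization of $I$ at a set of morphisms \cite[Tag 02MD]{Ker}.
\item[(Q3)] The augmentation ideal induces an equivalence $\Sp(\sA_{/\one})\simeq\sV$ from spectrum objects in augmented algebras to $\sV$ \cite[\S7.3.4]{HA}; see also \cite{BM, Fr}. We write $M\mapsto\one\oplus M$ for the resulting functor $\Omega^\infty\colon\sV\arr\sA_{/\one}$, and call its left adjoint the indecomposables.
\item[(Q4)] Let $\Lambda\in\CAlg(\sV)$. The operadic $E_n$-modules over $\Lambda$ form a presentably $E_n$-monoidal stable $\infty$-category $\Mod^{E_n}_\Lambda(\sV)$, whose $\infty$-category of $E_n$-algebras is $\sA_{\Lambda/}$. Its limits and colimits are computed in $\sV$. The forgetful functor from it to $\Lambda$-bimodules is monoidal, and the forgetful functor $\Mod_\Lambda(\sV)\arr\Mod^{E_n}_\Lambda(\sV)$ is $E_n$-monoidal \cite[\S\S3.4.1--3.4.4, 4.5.2, 5.1.3]{HA}. For $n=1$ it is the $\infty$-category of bimodules, and for $n=\infty$ it is $\Mod_\Lambda(\sV)$.
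\end{itemize}

\section{Loop spaces in a second model}\label{sec:loops}

Fix $\sA$, $\sC$ and $\Phi$ as in Theorem \ref{thm:main}. We use $\Phi$ and a chosen inverse to identify $\ho\sC$ with $\ho\sA$. Thus an object of $\sC$ is regarded as an algebra, and a morphism of $\sC$ determines a homotopy class of algebra maps. Initial objects, terminal objects and products are the same in $\sA$ and $\sC$, because they are characterized in the homotopy category. We do not yet know this for pullbacks or for cotensors with spaces.

For $X\in\sV$ and an algebra $B$, put
\[
B(X)=[X,B]=[FX,B],\qquad \pi_0B=B(\one).
\]
Then $\pi_0B$ is a ring and $B(X)$ is a left $\pi_0B$-module, naturally in $B\in\ho\sA$. We fix a set $\sG$ of objects of $\sV$ such that the functors $[X,-]$ for $X\in\sG$ jointly detect equivalences.

Let $M(X,B)=\Map_\sC(FX,B)$. For a space $K$, let $B^K$ be the cotensor formed in $\sC$, and let $LB=B^{S^1}$. The set of free homotopy classes $[K,M(X,B)]$ is $B^K(X)$. By the Yoneda lemma, $M(\one,B)$ is a ring object in the homotopy category of spaces, and $M(X,B)$ is a module over it. In particular $M(X,B)$ is a grouplike $H$-space. For $k\ge1$ we define the $\pi_0B$-module
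\[
T_k(X,B)=\pi_k(M(X,B),0),
\]
and we abbreviate $T_1$ to $T$.

\begin{lemma}\label{lem:cotensor}
Let $K$ be a wedge of $k$-spheres indexed on a set $J$, where $k\ge1$. Evaluation at the basepoint gives an exact sequence of $\pi_0(B^K)$-modules
\[
0\arr\prod_J T_k(X,B)\arr B^K(X)\arr B(X)\arr0,
\]
and $\pi_0(B^K)$ acts on the outer terms through $\pi_0B$. In particular, the kernel of $\pi_0(B^K)\arr\pi_0B$ has square zero.
\end{lemma}

\begin{proof}
Free and based homotopy classes into a connected $H$-space agree, and this identifies the kernel. Evaluation is split by the constant map $B\arr B^K$. It remains to see that the kernel for $\one$ annihilates the kernel for $X$. The action $M(\one,B)\times M(X,B)\arr M(X,B)$ is null on both axes, so it induces zero on $\pi_k$ at $(0,0)$. Hence the product of two elements of these kernels is null on each sphere of $K$.
\end{proof}

The first result that we need says that these modules are what they would be in $\sA$.

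\begin{theorem}\label{thm:loops}
For $X\in\sV$ and $k\ge1$ there is an isomorphism of $\pi_0B$-modules $T_k(X,B)\cong B(\Sigma^kX)$, natural in $B\in\ho\sA$.
\end{theorem}

\begin{definition}
Let $\sB\subset\sA$ be a small subcategory. A \emph{lift} on $\sB$ is a functor $G\colon\sB\arr\sC$ together with an isomorphism $\alpha\colon\ho G\cong\Phi|_{\ho\sB}$. An \emph{isomorphism of lifts} is a natural equivalence $\theta\colon G\arr G'$ such that $\alpha'\circ\ho\theta=\alpha$. We call $\sB$ \emph{closed} if it contains $FX$ for all $X\in\sG$ and is closed under finite limits and under the functors $B\mapsto B[t]$ and $B\mapsto B[\eps]$.
\end{definition}

\noindent Every small subcategory is contained in a small closed one.

\begin{theorem}\label{thm:ff}
Every lift on a closed subcategory is fully faithful.
\end{theorem}

\noindent Theorems \ref{thm:loops} and \ref{thm:ff} are proved in \S\ref{sec:pullbacks}.

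\section{Unique extension of maps of algebras}\label{sec:ext}

We describe two situations in which maps extend uniquely, first in $\sA$ and then in $\sC$. Let $\Lambda\in\CAlg(\sV)$. By a $\Lambda$-algebra we mean an $E_n$-algebra in $\Mod_\Lambda(\sV)$. If $R$ is a $\Lambda$-algebra and $f\colon R\arr B$ is a morphism of $\sA$, then $B$ is a left $\Lambda$-module. It need not be a $\Lambda$-algebra when $n$ is finite.

A \emph{test module} is a $\Lambda$-module presented as a sequential colimit $H=\colim_mH_m$ of dualizable $\Lambda$-modules. We say that $f$ \emph{annihilates} $H$ if
\[
\lim_m\,(H_m^\vee\otimes_\Lambda B)\simeq0 .
\]
This holds whenever the maps of the tower are null in $\sV$.

\begin{proposition}\label{prop:extA}
Let $j\colon R\arr R'$ be a map of $\Lambda$-algebras and let $f\colon R\arr B$ be a morphism of $\sA$. Suppose that the cofiber of $j$ lies in the localizing ideal of $\Mod_\Lambda(\sV)$ generated by a set of test modules annihilated by $f$. Then $\Map^{R/}_\sA(R',B)$ is contractible.
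\end{proposition}

\begin{proof}
By (Q4), the functor $\iota\colon\Mod_\Lambda(\sV)\arr\Mod^{E_n}_\Lambda(\sV)$ has a right adjoint $Z$. The adjunction passes to $E_n$-algebras \cite[\S7.3.2]{HA}. Hence the space in question is the space of $\Lambda$-algebra maps $R'\arr ZB$ under $R$.

Let $H$ be one of the given test modules and let $M$ be any $\Lambda$-module. Since $\iota$ is monoidal and preserves colimits,
\[
\Map(H\otimes_\Lambda M,ZB)\simeq\Map\bigl(\iota M,\ \lim_m\iota(H_m^\vee)\otimes B\bigr).
\]
The limit on the right has underlying object $\lim_m H_m^\vee\otimes_\Lambda B\simeq0$. Thus $ZB$ is local for the symmetric monoidal localization of $\Mod_\Lambda(\sV)$ that kills the given ideal. This localization induces one on $\Lambda$-algebras, and it inverts $j$. The result follows.
\end{proof}

\begin{definition}\label{def:properties}
Let $f\colon R\arr B$ be a morphism of $\ho\sA$.
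\begin{itemize}
\item[(a)] Let $t_1,t_2,\dotsc$ be commuting elements of $\pi_0R$. We call $f$ \emph{regular} for this sequence if, for all $X\in\sV$ and $m\ge0$, the element $t_{m+1}$ acts injectively on $B(X)/(t_1,\dotsc,t_m)B(X)$.
\item[(b)] Let $S\subset\pi_0R$ be a subset in which every element is the square of an element of $S$. We say that $f$ \emph{kills} $S$ if it sends every element of $S$ to $0\in\pi_0B$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:tests}
Let $R$ be a $\Lambda$-algebra and let $f\colon R\arr B$ be a morphism of $\sA$.
\begin{itemize}
\item[(i)] If $f$ is regular for the images of $t_1,t_2,\dotsc\in\pi_0\Lambda$, then it annihilates the Koszul module $\colim_m\,(\Lambda/t_1\otimes_\Lambda\dotsm\otimes_\Lambda\Lambda/t_m)$.
\item[(ii)] If $f$ sends the images of $s_1,s_2,\dotsc\in\pi_0\Lambda$ to zero, then it annihilates $\colim\,(\Lambda\xrightarrow{s_1}\Lambda\xrightarrow{s_2}\dotsm)$.
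\end{itemize}
\end{lemma}

\begin{proof}
In (ii) the maps of the tower are left multiplications by the $f(s_m)$, which are null. In (i), let $B_m=H_m\otimes_\Lambda B$. Induction on $m$ gives $B_m(X)=B(X)/(t_1,\dotsc,t_m)B(X)$. The $m$-th term of the tower is $\Sigma^{-m}B_m$, and the next term is the fiber of $t_{m+1}$ acting on it. Since $t_{m+1}$ is injective on $[X,\Sigma^{-m}B_m]$ for every $X$, the map from this fiber is null in $\sV$.
\end{proof}

The two properties in Definition \ref{def:properties} refer only to the homotopy category. This allows us to pass to $\sC$.

\begin{proposition}\label{prop:extC}
Let $j\colon R\arr R'$ be a morphism of $\sC$, and fix one of the properties (a) or (b) of maps out of $R$. Suppose that, in the homotopy category, every map with this property factors uniquely through $j$. Then $\Map^{R/}_\sC(R',B)$ is contractible for every morphism $R\arr B$ of $\sC$ with this property.
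\end{proposition}

\begin{proof}
Let $K$ be a wedge of $k$-spheres with $k\ge1$. We claim that a map $R\arr B^K$ has the property whenever its evaluation $R\arr B$ does. For (a), Lemma \ref{lem:cotensor} and Theorem \ref{thm:loops} express the $\pi_0R$-module $B^K(X)$ as an extension of $B(X)$ by a product of copies of $B(\Sigma^kX)$. Regularity of a sequence passes to products and extensions of modules. For (b), the set $S$ maps into an ideal of square zero by Lemma \ref{lem:cotensor}. Every element of $S$ is the square of an element of $S$, so it maps to zero.

Let $Y\subset\Map_\sC(R,B)$ be the union of the components with the property, and let $Y'$ be its preimage in $\Map_\sC(R',B)$. By the claim and the hypothesis, $[K,Y']\arr[K,Y]$ is bijective when $K$ is a point or a wedge of $k$-spheres. By Lemma \ref{lem:whitehead}, the map $Y'\arr Y$ is an equivalence. Its fibers are the spaces in the statement.
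\end{proof}

\section{The algebra associated to a diagram}\label{sec:rees}

Let $I$ be a small poset and let $A_\bullet\colon I\arr\sA$ be a diagram.

\begin{construction}\label{con:rees}
Let $\sD$ be the poset of downward closed subsets of $I$. Embed $I$ in $\sD$ by $a\mapsto\dn a=\{b\mid b\le a\}$, and extend $A_\bullet$ to $\sD$ by left Kan extension, so that $A_{\dn a}\simeq A_a$.

Take a variable $t_x$ for each $x=(a,i)\in I\times\{1,2,\dotsc\}$, together with its $2$-power roots. The monomials $t^\gamma$ in these variables are indexed by the commutative monoid
\[
\Gamma=\bigoplus_x\bZ[1/2]_{\ge0}.
\]
Let $\Lambda=\one[\Gamma]\in\CAlg(\sV)$. We augment it by sending $t^\gamma$ to zero for all $\gamma\ne0$. Let $\supp\gamma$ be the union of the sets $\dn a$ for which some coordinate $\gamma_{(a,i)}$ is nonzero. This defines a homomorphism $\supp\colon(\Gamma,+)\arr(\sD,\cup)$. For $Y\colon\sD\arr\sV$, put
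\[
\Theta(Y)=\bigoplus_{\gamma\in\Gamma}Y(\supp\gamma).
\]
Since $\cup$ is the coproduct in $\sD$, its Day convolution is the pointwise tensor product on $\Fun(\sD,\sV)$. Restriction along a symmetric monoidal functor is lax symmetric monoidal for Day convolution, and the sum over $\Gamma$ is symmetric monoidal. Thus $\Theta$ is lax symmetric monoidal. It sends the unit to $\Lambda$, so it refines to an exact lax symmetric monoidal functor
\[
\Theta\colon\Fun(\sD,\sV)\arr\Mod_\Lambda(\sV).
\]
The module $\Theta(Y)$ is $\Gamma$-graded, and $t^{\gamma'}$ acts by the maps $Y(\supp\gamma)\arr Y(\supp(\gamma+\gamma'))$.

For $U\in\sD$, define the $\Lambda$-algebra
\[
R_U=\Theta(A_{U\cup-})=\bigoplus_{\gamma\in\Gamma}A_{U\cup\supp\gamma}.
\]
It is functorial in $U$, and the inclusion of degree zero is a natural map of algebras $A_U\arr R_U$. We set $R=R_\varnothing$ and $R_a=R_{\dn a}$.
\end{construction}

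For each variable, form the graded $\Lambda$-module
\[
\fm_x=\colim\bigl(\Lambda\xrightarrow{t_x^{1/2}}\Lambda\xrightarrow{t_x^{1/4}}\Lambda\arr\dotsm\bigr).
\]
It maps to $\Lambda$ by $t_x,t_x^{1/2},t_x^{1/4},\dotsc$ on the successive terms, and we write $\Lambda/\fm_x$ for the cofiber.

\begin{lemma}\label{lem:quotient}
Let $J$ be a set of variables. Then $\Theta(Y)\otimes_\Lambda\bigotimes_{x\in J}\Lambda/\fm_x$ is the quotient of $\Theta(Y)$ consisting of the summands with $\gamma_x=0$ for all $x\in J$. In particular, the composite $A_U\arr R_U\arr R_U\otimes_\Lambda\one$ is an equivalence.
\end{lemma}

\begin{proof}
An infinite tensor product is the filtered colimit of the finite ones, so we may add one variable $x$ at a time. Let $M$ be the quotient obtained so far. The part of $M\otimes_\Lambda\fm_x$ in degree $\gamma$ is $\colim_mM_{\gamma-2^{-m}e_x}$, where $e_x$ is the degree of $t_x$ and $M$ vanishes in degrees outside $\Gamma$. If $\gamma_x=0$, all the terms vanish. If $\gamma_x>0$, then for large $m$ the degrees $\gamma-2^{-m}e_x$ and $\gamma$ have the same nonzero coordinates, so the colimit maps to $M_\gamma$ by an equivalence. This proves the first claim. Applying it to the unit and to the set of all variables gives $\bigotimes_x\Lambda/\fm_x\simeq\one$, and the second claim follows.
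\end{proof}

The lemma provides natural maps $R_a\arr R_a\otimes_\Lambda\one\simeq A_a$. We therefore have maps of $I$-diagrams in $\sA$
\[
R\arr R_\bullet\arr A_\bullet ,
\]
where the first diagram is constant.

\begin{proposition}\label{prop:rees}
Let $a\le b$ in $I$.
\begin{itemize}
\item[(i)] In the homotopy category, $R\arr R_b$ factors uniquely through $R\arr R_a$, and $R_a\arr A_b$ factors uniquely through $R_a\arr A_a$.
\item[(ii)] For any representatives of these maps in $\sC$, the spaces $\Map^{R/}_\sC(R_a,R_b)$ and $\Map_\sC^{R_a/}(A_a,A_b)$ are contractible.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with $R\arr R_a$. Write $t_i=t_{(a,i)}$, and let $\fk$ be the Koszul module of this sequence. The cofiber of $R\arr R_a$ is $\Theta(Y)$ for a functor $Y$ with $Y(U)\simeq0$ whenever $a\in U$. By Lemma \ref{lem:quotient}, the map
\[
\Theta(Y)\arr\Theta(Y)\otimes_\Lambda\bigotimes_i\Lambda/\fm_{(a,i)}
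\]
is an equivalence. It factors through $\Theta(Y)\otimes_\Lambda\fk$, because $\Lambda\arr\Lambda/\fm_x$ factors through $\Lambda/t_x$. Hence $\Theta(Y)$ lies in the localizing ideal generated by $\fk$. By Proposition \ref{prop:extA} and Lemma \ref{lem:tests}, every map out of $R$ that is regular for $t_1,t_2,\dotsc$ factors uniquely through $R_a$ in the homotopy category.

The map $R\arr R_b$ is regular for this sequence. Indeed $\dn a\subset\dn b$, so $t_i$ carries each summand of $R_b$ to the next by an equivalence. As a module over $\one[t_1,\dotsc,t_m]$, the object $R_b$ is therefore extended from the sum of the summands with $\gamma_{(a,i)}<1$ for $i\le m$. It follows that each $t_i$ is a split monomorphism in $\sV$ on the quotient by the preceding ones.

Next consider $R_a\arr A_a$, and let $S=\{t^\gamma\mid\gamma\ne0\}\subset\pi_0R_a$. By Lemma \ref{lem:quotient}, the cofiber of this map lies in the localizing ideal generated by the $\fm_x$. By Proposition \ref{prop:extA} and Lemma \ref{lem:tests}, every map out of $R_a$ that kills $S$ factors uniquely through $A_a$ in the homotopy category. The map $R_a\arr A_b$ kills $S$, since $\Lambda$ acts on $A_b$ through the augmentation.

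This proves (i). It also verifies the hypothesis of Proposition \ref{prop:extC} in both cases, which gives (ii).
\end{proof}

\section{Comparison of models}\label{sec:models}

We first lift $\Phi$ on small subcategories, and then assemble the lifts.

\begin{proposition}\label{prop:local}
Let $\sB\subset\sA$ be a small subcategory. Then there is a lift on $\sB$. Furthermore, there is a small subcategory $\sB^+\supset\sB$ such that, for any two lifts on $\sB^+$:
\begin{itemize}
\item[(i)] their restrictions to $\sB$ are isomorphic lifts;
\item[(ii)] any two isomorphisms between them have homotopic restrictions to $\sB$.
\end{itemize}
\end{proposition}

\begin{proof}
By (Q2), choose a localization $A_\bullet\colon I\arr\sB$ with $I$ a poset, and apply Construction \ref{con:rees} to it. Choose morphisms $R\arr R_a$ of $\sC$ in the given homotopy classes. By Proposition \ref{prop:rees}(ii) and Lemma \ref{lem:diagram}(i), they extend to a map of diagrams $R\arr R'_\bullet$ in $\sC$ with $R'_a=R_a$. By Proposition \ref{prop:rees}(i), the diagrams $R'_\bullet$ and $R_\bullet$ agree in the homotopy category.

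Now choose morphisms $R'_a\arr A_a$ of $\sC$ in the given classes. The same two steps give a map $R'_\bullet\arr A'_\bullet$ in $\sC$, where $A'_\bullet$ agrees with $A_\bullet$ in the homotopy category. In particular $A'_\bullet$ inverts every morphism that $A_\bullet$ inverts. So it factors through a functor $G\colon\sB\arr\sC$. Since $I\arr\ho\sB$ is a localization of ordinary categories, the agreement over $I$ descends to an isomorphism $\ho G\cong\Phi|_{\ho\sB}$. This is a lift.

Let $\sB^+$ be obtained from $\sB$ by adjoining $R$ and all the $R_a$. Given lifts $(G,\alpha)$ and $(G',\alpha')$ on $\sB^+$, put $\beta=(\alpha')^{-1}\alpha$. Let $E$ be the space of maps of diagrams
\[
\xymatrix{
GR\ar[r]\ar[d]_u & GR_\bullet\ar[r]\ar[d]^v & GA_\bullet\ar[d]^w\\
G'R\ar[r] & G'R_\bullet\ar[r] & G'A_\bullet}
\]
in which $u$ has homotopy class $\beta_R$. For given $u$, the space of choices of $v$ is contractible by Proposition \ref{prop:rees}(ii) and Lemma \ref{lem:diagram}(ii). By Proposition \ref{prop:rees}(i), the components of $v$ have the classes $\beta_{R_a}$. For the same reasons, the space of choices of $w$ is then contractible, and the components of $w$ have the classes $\beta_{A_a}$. Therefore $E$ is nonempty and connected.

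The restriction functor $\Fun(\sB,\sC)\arr\Fun(I,\sC)$ is fully faithful. A point of $E$ thus gives an isomorphism of lifts on $\sB$, which proves (i). Two isomorphisms of lifts on $\sB^+$ give two points of $E$, and a path between them proves (ii).
\end{proof}

Call a lift on $\sB$ \emph{extendable} if, for every small $\sB'\supset\sB$, it is isomorphic to the restriction of a lift on $\sB'$. The restriction to $\sB$ of any lift on $\sB^+$ is extendable, as one sees by comparing it with a lift on $\sB^+\cup\sB'$. Any two extendable lifts on $\sB$ are isomorphic, by Proposition \ref{prop:local}(i). Restrictions of extendable lifts are extendable, and extendable lifts are fully faithful by Theorem \ref{thm:ff}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\sA$ is presentable, it has a small dense subcategory $\sA_0$. Let $\sA_1=\sA_0^+$.

(i) Choose an extendable lift $G_1$ on $\sA_1$, and let $G\colon\sA\arr\sC$ be the left Kan extension of $G_1|_{\sA_0}$. Let $\sB\supset\sA_1$ be small and let $(G',\alpha')$ be an extendable lift on $\sB$. Choose an isomorphism of lifts $G_1\simeq G'|_{\sA_1}$. Its restriction to $\sA_0$ is unique up to homotopy by Proposition \ref{prop:local}(ii), and it extends uniquely to a transformation $\theta\colon G|_\sB\arr G'$. For $B\in\sB$, put
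\[
\alpha_B=\alpha'_B\circ\theta_B\in[GB,\Phi B].
\]
This class does not depend on $(G',\alpha')$, because any two extendable lifts on $\sB$ are isomorphic. It is unchanged when $\sB$ is enlarged, because extendable lifts restrict to extendable lifts. We obtain a natural transformation $\alpha\colon\ho G\arr\Phi$ on all of $\ho\sA$.

For $B,B'\in\sB$, consider the composite
\[
\Map_\sA(B,B')\arr\Map_\sC(G'B,G'B')\xrightarrow{\theta_B^*}\Map_\sC(GB,G'B')\simeq\lim_{A\to B}\Map_\sC(G'A,G'B'),
\]
where $A$ runs through $\sA_0$. The first map is an equivalence because $G'$ is fully faithful. The composite is an equivalence because, in addition, $\sA_0$ is dense. Hence $\alpha_B$ induces a bijection $[\Phi B,\Phi B']\arr[GB,\Phi B']$. Since $\sB$ is arbitrary and $\Phi$ is essentially surjective, $\alpha_B$ is an isomorphism. It follows that $\theta$ is an equivalence for each $\sB$. Thus $G$ is fully faithful and essentially surjective.

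(ii) Let $\beta\colon\ho G\cong\ho G'$ be given and take $\Phi=\ho G'$. Then $(G,\beta)$ and $(G',\id)$ restrict to extendable lifts on every small subcategory. For each small $\sB\supset\sA_1$, choose an isomorphism of lifts $\theta_\sB$ between them. By Proposition \ref{prop:local}(ii), the homotopy class of $\theta_\sB|_{\sA_0}$ depends neither on $\sB$ nor on the choice.

Since $G$ preserves colimits, it is the left Kan extension of $G|_{\sA_0}$. Hence a transformation out of $G$, defined on $\sA$ or on $\sB$, is determined by its restriction to $\sA_0$. The class just found therefore extends to a transformation $\theta\colon G\arr G'$ that restricts to $\theta_\sB$ on every $\sB$. In particular $\ho\theta=\beta$. Any other transformation inducing $\beta$ has the same restriction to $\sA_0$ up to homotopy, so it is homotopic to $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rings}]
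The underlying $\infty$-category of a model category is locally small and has small limits and colimits \cite[Chapter 7]{Cis}. Apply Theorem \ref{thm:main} with $\sV$ the $\infty$-category of spectra, and with $n=\infty$ or $n=1$. Symmetric ring spectra and commutative symmetric ring spectra of simplicial sets form combinatorial model categories. Two combinatorial model categories with equivalent underlying $\infty$-categories are connected by Quillen equivalences \cite{Dug}, \cite[\S A.3.7]{HTT}.
\end{proof}

\section{Comparison of commutative algebras and their units}\label{sec:units}

Theorem \ref{thm:main} turns questions about equivalences of homotopy categories into questions about equivalences of $\infty$-categories. For commutative algebras the latter are settled by the next proposition. It is a monoidal refinement of the theorem (Q3) of Basterra and Mandell. It does not involve homotopy categories, and we include a proof for completeness.

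\begin{proposition}\label{prop:reconstruct}
The functor $\CAlg(-)$ identifies the space of symmetric monoidal equivalences $\sV\arr\sV'$ with the space of equivalences $\CAlg(\sV)\arr\CAlg(\sV')$.
\end{proposition}

\begin{proof}
Let $\sA=\CAlg(\sV)$. Its coproduct is $\otimes$, which preserves finite limits in each variable. We will recover the symmetric monoidal forgetful functor $U\colon\sA\arr\sV$ by constructions that depend only on the $\infty$-category $\sA$.

Let $\sN$ be the $\infty$-category of nonunital commutative algebras in $\sV$, with the tensor product inherited from $\sV$. Give the arrow categories $\Ar(\sA)$ and $\Ar(\sN)$ the pullback product, which is the symmetric monoidal structure dual to the pushout product. The functor $\fib\colon\Ar(\sN)\arr\sN$ is right adjoint to the symmetric monoidal embedding $J\mapsto(J\to0)$. It is itself symmetric monoidal, because $\otimes$ is left exact. The forgetful functor $\sA\arr\sN$ thus factors through symmetric monoidal functors
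\[
\sA\xrightarrow{B\mapsto(B\to0)}\Ar(\sA)\xrightarrow{\ \fib\ }\sN .
\]
The second has the fully faithful left adjoint $J\mapsto(J_+\to\one)$, where $J_+$ is the unitalization. It is therefore a localization, and hence a symmetric monoidal localization \cite[\S4.1.7]{HA}. The maps that it inverts are those inverted by $(B\to D)\mapsto\one\times_DB$, and this class depends only on $\sA$. So $\sA$ determines the symmetric monoidal functor $\sA\arr\sN$.

Regard $\Sp(\sN)$ as the reduced excisive functors from finite pointed spaces to $\sN$. It spans a full suboperad of the Day convolution $\infty$-operad \cite[\S2.2.6]{HA}. An $r$-ary operation is a natural transformation
\[
E_1(K_1)\otimes\dotsm\otimes E_r(K_r)\arr E(K_1\wedge\dotsm\wedge K_r).
\]
Both sides are reduced and excisive in each variable. For $r\ge1$, such functors form the $r$-fold stabilization of $\sN\simeq\sA_{/\one}$. By (Q3), evaluation at $(S^0,\dotsc,S^0)$ identifies this with $\sV$. Hence the map of $\infty$-operads $\Sp(\sN)\arr\sV$ given by $E\mapsto E(S^0)$ is an equivalence in all positive arities. So $\sA$ determines $\sV$ as a nonunital symmetric monoidal $\infty$-category. A unit is unique when it exists, and a nonunital symmetric monoidal functor that preserves the unit up to homotopy has a unique unital refinement \cite[\S5.4.4]{HA}. We have therefore recovered $\sV$ as a symmetric monoidal $\infty$-category.

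Finally, let $e$ be the nonunital commutative algebra in $\Sp(\sN)$ that corresponds to the unit of $\sV$. The pointwise tensor product is a map of $\infty$-operads $\sN\times\Sp(\sN)\arr\Sp(\sN)$. The composite
\[
\sA\arr\sN\xrightarrow{-\otimes e}\Sp(\sN)\simeq\sV
\]
is $U$ as a nonunital symmetric monoidal functor, and so it determines $U$.

All of these steps are functorial for equivalences. An equivalence $G\colon\CAlg(\sV)\arr\CAlg(\sV')$ therefore induces, naturally in $G$, a symmetric monoidal equivalence $g\colon\sV\arr\sV'$ together with a monoidal equivalence $U'G\simeq gU$. Every object of $\sA$ is uniquely a commutative algebra for the coproduct, so applying $\CAlg(-)$ gives $G\simeq\CAlg(g)$. Conversely, the identification $\Sp(\sN)\simeq\sV$ is natural in $\sV$, so the construction applied to $\CAlg(g)$ returns $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
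For (i), Theorem \ref{thm:main} gives an equivalence between the $\infty$-categories of algebras. It preserves the initial object, so it induces $\sV\simeq\sV'$ by (Q3). Part (ii) is the combination of Theorem \ref{thm:main} and Proposition \ref{prop:reconstruct}. Part (iii) follows because $k\mapsto\Mod_k$ is a fully faithful functor from commutative ring spectra to presentably symmetric monoidal stable $\infty$-categories \cite[\S7.1.2]{HA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
The space of symmetric monoidal self-equivalences of the $\infty$-category of spectra is contractible \cite[\S4.8.2]{HA}. The first statement now follows from Theorem \ref{thm:base}(ii). In particular, any equivalence between the homotopy categories of two of the four standard models is isomorphic to the one derived from the standard Quillen equivalences. Lind \cite{Lind} proves that those commute with $\Omega^\infty$, $\mathrm{GL}_1$ and $gl_1$.
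\end{proof}

\section{Module functors and their tangent functors}\label{sec:tangent}

It remains to prove Theorems \ref{thm:loops} and \ref{thm:ff}. In this section we work entirely in $\sA$. We show that functors like $T(X,-)$ are controlled by their values on dual numbers.

\begin{definition}
A \emph{module functor} is a functor $T$ from $\ho\sA$ to abelian groups, with a natural left $\pi_0B$-module structure on $T(B)$, whose underlying functor to sets is $[W,-]$ for some algebra $W$. Its \emph{tangent functor} is
\[
T'(B)=\ker\bigl(T(B[\eps])\arr T(B)\bigr).
\]
\end{definition}

\noindent We augment $W$ by a representative of $0\in T(\one)$, and we write $N\in\sV$ for its indecomposables.

\begin{lemma}\label{lem:kernel}
If the algebra map $p\colon E\arr B$ has a section $s$, then
\[
\ker\bigl(T(E)\arr T(B)\bigr)\cong\pi_0\Map_{\sA_{/\one}}(W,\one\times_BE).
\]
\end{lemma}

\begin{proof}
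Let $Y=\Map_\sA(W,E)$ and $Z=\Map_\sA(W,B)$. The mapping space in the statement is the fiber of $Y\arr Z$ over $0$. It suffices to show that $\pi_1(Y,y)\arr\pi_1(Z,0)$ is onto for each point $y$ of this fiber. Evaluating $T$ on cotensors in $\sA$ shows that $Y$ and $Z$ are abelian groups in the homotopy category of spaces, and that $p$ and $s$ induce homomorphisms. If $z$ is a loop at $0$, then $y+s(z)$ is a free loop in the component of $y$ whose image is freely homotopic to $z$. This is enough, since $\pi_1(Z,0)$ is abelian.
\end{proof}

For a finite pointed simplicial set $K$, let $S^0\vee K$ be the pointed commutative monoid in which $S^0$ provides the unit and all products of points of $K$ are zero. The functor
\[
K\longmapsto\one\times_B\bigl(B\otimes\Sigma^\infty(S^0\vee K)\bigr)
\]
has augmentation ideal $B\otimes\Sigma^\infty K$. It is therefore a spectrum object of $\sA_{/\one}$. By (Q3) we have equivalences, natural in $B$ and $K$,
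\begin{equation}\label{eq:trivial}
\one\times_B\bigl(B\otimes\Sigma^\infty(S^0\vee K)\bigr)\simeq\one\oplus(B\otimes\Sigma^\infty K).
\end{equation}
Let $\tau$ be the endomorphism of $B[t,\eps]$ that fixes $B[t]$ and sends $\eps$ to $t\eps$.

\begin{lemma}\label{lem:tangent}
There is a natural bijection of pointed sets $T'(B)\cong[N,B]$. Consequently:
\begin{itemize}
\item[(i)] $T'$ is a module functor;
\item[(ii)] the scalar $t\in\pi_0B[t]$ acts injectively on $T'(B[t])$;
\item[(iii)] the sequence $T'(B[t])\xrightarrow{\ \tau\ }T'(B[t])\xrightarrow{t\mapsto0}T'(B)\arr0$ is exact.
\end{itemize}
\end{lemma}

\begin{proof}
The bijection follows from Lemma \ref{lem:kernel} and \eqref{eq:trivial} with $K=S^0$. It shows that $FN$ corepresents $T'$, which gives (i). The map $B[t]\arr B[t^{\pm1}]$ is a split monomorphism in $\sV$, so $T'(B[t])$ embeds in $T'(B[t^{\pm1}])$. The scalar $t$ is invertible there, which gives (ii).

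The map $\tau$ extends to an endomorphism of $B[t]\otimes\Sigma^\infty(S^0\vee K)$, natural in $K$, that multiplies the points of $K$ by $t$. Under (Q3), this map of spectrum objects corresponds to $t\colon B[t]\arr B[t]$. So the sequence in (iii), as a sequence of pointed sets, is obtained by applying $[N,-]$ to the split cofiber sequence $B[t]\xrightarrow{t}B[t]\arr B$.
\end{proof}

\begin{proposition}\label{prop:nakayama}
A linear natural transformation $T_1\arr T_2$ of module functors is an isomorphism if it induces an isomorphism $T_1'\arr T_2'$.
\end{proposition}

\begin{proof}
Represent the transformation by a map $\varphi\colon W_2\arr W_1$ of augmented algebras. By Lemma \ref{lem:tangent}, the map $[N_1,B]\arr[N_2,B]$ is bijective for every algebra $B$. Every $M\in\sV$ is a retract of the algebra $\one\oplus M$, so $N_2\arr N_1$ is an equivalence. Call an augmented algebra $E$ \emph{local} if $\Map_{\sA_{/\one}}(\varphi,E)$ is an equivalence. Then each $\one\oplus M$ is local, and pullbacks of local algebras are local.

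We claim that $E_k=\one\times_B(B[t]/t^{k+1})$ is local for all $B$ and $k$. We have $E_0=\one$. For $k\ge1$, let $\Pi_k=\{1,t,\dotsc,t^k,0\}$. Form a pointed monoid $\widetilde\Pi_k$ by attaching an interval from $t^k$ to $0$, and letting the product of a point of the interval with anything other than $1$ be zero. Collapsing the interval is a weak equivalence $\widetilde\Pi_k\arr\Pi_{k-1}$. Sending $t$ to zero gives a square of pointed commutative monoids
\[
\xymatrix{\Pi_k\ar[r]\ar[d]&\widetilde\Pi_k\ar[d]\\ S^0\ar[r]&S^0\vee S^1}
\]
which is a homotopy pushout of pointed spaces. After applying $B\otimes\Sigma^\infty(-)$ it is a pullback of algebras. By \eqref{eq:trivial}, $E_k\simeq E_{k-1}\times_{\one\oplus\Sigma B}\one$, and the claim follows by induction. By Lemma \ref{lem:kernel}, precomposition with $\varphi$ is therefore a bijection
\begin{equation}\label{eq:jets}
\ker\bigl(T_1(B[t]/t^{k+1})\to T_1(B)\bigr)\arr\ker\bigl(T_2(B[t]/t^{k+1})\to T_2(B)\bigr).
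\end{equation}

Let $\rho_i\colon W_i\arr W_i[t]$ be the element $t\cdot\id$ of $T_i(W_i[t])$. Linearity gives $\rho_1\varphi=\varphi[t]\rho_2$. Let $e_{i,k}\colon W_i\arr W_i$ be the coefficient of $t^k$ in $\rho_i$, a morphism of $\ho\sV$. We claim that the composite
\begin{equation}\label{eq:grading}
W_i\xrightarrow{\ \rho_i\ }\bigoplus_kW_i\xrightarrow{(e_{i,k})_k}W_i
\end{equation}
is the identity. To see this, consider the equation $t\cdot(s\cdot\id)=(ts)\cdot\id$ between maps $W_i\arr W_i[s,t]$. Compose both sides with the map $W_i[s,t]\arr W_i$ in $\sV$ that is the identity on each summand $s^kt^k$ and zero on the other summands. The left side gives \eqref{eq:grading}, and the right side gives $1\cdot\id=\id$.

Fix $k$, and let $\bar\rho_i$ be the reduction of $\rho_i$ modulo $t^{k+1}$. Since $0\cdot\id=0$, it lies in the kernel appearing in \eqref{eq:jets} for $B=W_i$. By surjectivity of \eqref{eq:jets} for $B=W_2$, there is an element $u\colon W_1\arr W_2[t]/t^{k+1}$ of the kernel with $u\varphi=\bar\rho_2$. Then $\varphi[t]u\varphi=\bar\rho_1\varphi$, so injectivity for $B=W_1$ gives $\varphi[t]u=\bar\rho_1$. The coefficient $u_k\colon W_1\arr W_2$ of $t^k$ in $u$ thus satisfies
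\[
u_k\varphi=e_{2,k},\qquad\varphi u_k=e_{1,k}.
\]
By \eqref{eq:grading} and the equation $\rho_1\varphi=\varphi[t]\rho_2$, the map $(u_k)_k\circ\rho_1$ is a two-sided inverse of $\varphi$ in $\ho\sV$. Hence $\varphi$ is an equivalence.
\end{proof}

\section{Comparison of pullbacks and loop spaces}\label{sec:pullbacks}

We return to $\sC$. For fixed $X$, the functor $T(X,-)$ of \S\ref{sec:loops} is a module functor, since it is corepresented by the pushout $\one\amalg_{FX}\one$ formed in $\sC$. We write $T'(X,-)$ for its tangent functor.

\begin{lemma}\label{lem:mv}
Let $Q=B_1\times_DB_2$ be a pullback in $\sC$.
\begin{itemize}
\item[(i)] The Mayer--Vietoris sequence of the spaces $M(X,-)$,
\[
T(X,B_1)\oplus T(X,B_2)\to T(X,D)\xrightarrow{\partial}Q(X)\to B_1(X)\oplus B_2(X)\to D(X),
\]
is an exact sequence of $\pi_0Q$-modules.
\item[(ii)] Let $e\in[Q,Q]$ be a map over $B_1\times B_2$ in the homotopy category, and let $J$ be its kernel on $Q(X)$. Then there is a $\pi_0Q$-linear map $d\colon J\arr T(X,D)$ such that $\partial d$ is the inclusion of $J$.
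\end{itemize}
\end{lemma}

\begin{proof}
Form $Q'=Q\times_{B_1\times B_2}Q$ in $\sC$, with projections $q_1,q_2$. Then $Q'\simeq Q\times_DLD$, with $q_1$ as the first projection. The free loop fibration of the grouplike $H$-space $M(X,D)$ is trivial. Hence the map $Q'\arr LD$ identifies the kernel of $q_1$ on $Q'(X)$ with $T(X,D)$. The connecting map $\partial$ is the restriction of $q_2$ to this kernel. By Lemma \ref{lem:cotensor}, $\pi_0Q'$ acts on the kernel through $\pi_0Q'\xrightarrow{q_1}\pi_0Q\arr\pi_0D$. The diagonal $Q\arr Q'$ is a section of both projections, so $\partial$ is linear. This proves (i).

For (ii), choose $c\colon Q\arr Q'$ with $q_1c=e$ and $q_2c=\id$. It carries $J$ into the kernel of $q_1$, and we let $d$ be this restriction. For $b\in\pi_0Q$, the element $c(b)$ acts on the kernel through the image of $e(b)$ in $\pi_0D$. That is also the image of $b$, so $d$ is linear.
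\end{proof}

For an algebra $B$, consider the diagram
\begin{equation}\label{eq:cospan}
B[t]\xrightarrow{\ \sigma\ }B[t,\eps]\xleftarrow{\ \tau\ }B[t,\eps],
\end{equation}
where $\sigma$ is the inclusion. Let $P=P_B$ be its pullback in $\sA$, with projections $p_1\colon P\arr B[t]$ and $p_2\colon P\arr B[t,\eps]$. Since $\tau\sigma=\sigma$, the map $p_1$ has a section. Let $K_P\subset P(X)$ be the kernel of $(p_1,p_2)$. It is also the kernel of $p_2$ alone, because $\sigma p_1=\tau p_2$ and $\sigma$ is split injective.

The fiber of $p_2$ is equivalent, as a left $P$-module, to the fiber of $\sigma$. Thus $[X,\fib p_2]\cong B[t](\Sigma X)$, with $\pi_0P$ acting through $p_1$. In the exact sequence
\begin{equation}\label{eq:fiber}
B[t,\eps](\Sigma X)\arr B[t](\Sigma X)\arr K_P\arr0
\end{equation}
of this fiber, the first map sends $a+b\eps$ to $tb$. Therefore $K_P\cong B(\Sigma X)$, where $\pi_0P$ acts through the surjection $\pi_0P\arr\pi_0B[t]\arr\pi_0B$.

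\begin{lemma}\label{lem:minimal}
Let $f\colon B\arr B'$ be a map of algebras. Let $g\colon P_B\arr P_{B'}$ be any map with $p_1g=f[t]p_1$ and $p_2g=f[t,\eps]p_2$ in $\ho\sA$. Then the restriction of $g$ to $K_P\cong B(\Sigma X)$ is $f_*$. If $f$ is the identity, then $g$ is an equivalence.
\end{lemma}

\begin{proof}
Choose a homotopy of algebra maps $p_2g\simeq f[t,\eps]p_2$. It induces a map of the fibers of $p_2$, and hence a map $\hat g\colon B[t](\Sigma X)\arr B'[t](\Sigma X)$. This map is semilinear over $g$ and compatible with the sequences \eqref{eq:fiber}. Compatibility gives $\hat g(tb)=tf_*(b)$. The map $g$ carries a lift of $t$ in $\pi_0P_B$ to a lift of $t$ in $\pi_0P_{B'}$, so semilinearity gives $\hat g(tb)=t\hat g(b)$. Since $t$ acts injectively, $\hat g=f_*$. This proves the first claim. When $f$ is the identity, $g$ induces the identity on $K_P$ and on $P(X)/K_P$ for every $X$, so it is an equivalence.
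\end{proof}

Now choose any representatives of \eqref{eq:cospan} in $\sC$, and let $Q=Q_B$ be their pullback in $\sC$. Let $K_Q\subset Q(X)$ be the kernel of the two projections. We have
\[
T(X,B[t,\eps])=T(X,B[t])\oplus T'(X,B[t]).
\]
The first summand is the image of $\sigma$, and $\tau$ preserves both summands. By Lemmas \ref{lem:mv}(i) and \ref{lem:tangent}(iii), $\partial$ induces an isomorphism
\begin{equation}\label{eq:KQ}
T'(X,B)\cong K_Q .
\end{equation}
It is linear, where $\pi_0Q$ acts on the left side through $\pi_0Q\arr\pi_0B[t]\arr\pi_0B$.

Both $P$ and $Q$ are weak pullbacks of \eqref{eq:cospan} in the homotopy category. Hence there are maps $i\colon P\arr Q$ and $r\colon Q\arr P$ in that category which commute with the projections.

\begin{proposition}\label{prop:pullback}
Every such map $i$ restricts to an isomorphism $K_P\cong K_Q$. The resulting isomorphism $T'(X,B)\cong B(\Sigma X)$ is $\pi_0B$-linear and natural in $B$.
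\end{proposition}

\begin{proof}
By Lemma \ref{lem:minimal}, $ri$ is an isomorphism. After replacing $r$ by $(ri)^{-1}r$, we may assume that $ri=\id$. Then $K_Q=i(K_P)\oplus J$, where $J$ is the kernel of $e=ir$ on $Q(X)$.

Compose the map $d$ of Lemma \ref{lem:mv}(ii) with the projection to $T'(X,B[t])$. Since $\partial$ kills the other summand, the result is an injective $\pi_0Q$-linear map
\[
J\arr T'(X,B[t]).
\]
Choose $\tilde t\in\pi_0Q$ lying over $t\in\pi_0B[t]$. By \eqref{eq:KQ} it annihilates $K_Q$, and hence $J$. By Lemma \ref{lem:tangent}(ii) it acts injectively on $T'(X,B[t])$. Therefore $J=0$, which proves the first claim.

The resulting isomorphism is $\pi_0P$-linear, and so it is $\pi_0B$-linear. A map $f\colon B\arr B'$ induces a map of diagrams \eqref{eq:cospan} in the homotopy category. By choosing homotopies for its two squares, we lift it to $\sC$. This gives a map $Q_f\colon Q_B\arr Q_{B'}$ that commutes with the connecting maps, so it induces $T'(X,f)$ under \eqref{eq:KQ}. Lemma \ref{lem:minimal} applies to $rQ_fi\colon P_B\arr P_{B'}$, and naturality follows.
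\end{proof}

The next statement has the form of the Kock--Lawvere axiom of synthetic differential geometry \cite{Kock}.

\begin{proposition}\label{prop:epsilon}
The map $T(X,B)\arr T'(X,B)$ given by $\gamma\mapsto\eps\cdot\gamma$ is a natural isomorphism of $\pi_0B$-modules.
\end{proposition}

\begin{proof}
The map is linear because $\eps$ is central. By Proposition \ref{prop:nakayama}, it suffices to examine the induced map of tangent functors, for which we use the variable $\delta$. Its source is $T'(X,B)\subset T(X,B[\delta])$. Its target consists of the elements of $T(X,B[\delta,\eps])$ that vanish under both $\delta\mapsto0$ and $\eps\mapsto0$. Regarding $\delta$ as the variable that defines $T'$, we may write this map as
\[
\eps\cdot(-)\colon T'(X,B)\arr\ker\bigl(T'(X,B[\eps])\arr T'(X,B)\bigr).
\]
Apply Proposition \ref{prop:pullback} to the algebras $B$ and $B[\eps]$. It identifies the map with multiplication by $\eps$ from $B(\Sigma X)$ to the kernel of $B[\eps](\Sigma X)\arr B(\Sigma X)$, which is an isomorphism.
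\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
The case $k=1$ follows from Propositions \ref{prop:pullback} and \ref{prop:epsilon}. The space $M(X,LB)$ is the free loop space of $M(X,B)$, compatibly with the action of $\pi_0B$. For $k>1$, induction therefore gives natural isomorphisms of $\pi_0B$-modules
\begin{align*}
T_k(X,B)&\cong\ker\bigl(T_{k-1}(X,LB)\arr T_{k-1}(X,B)\bigr)\\
&\cong\ker\bigl(LB(\Sigma^{k-1}X)\arr B(\Sigma^{k-1}X)\bigr)\\
&= T(\Sigma^{k-1}X,B)\cong B(\Sigma^kX).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ff}]
Let $(G,\alpha)$ be a lift on a closed subcategory $\sB$, and use $\alpha$ to identify $GB$ with $B$ in the homotopy category. For $X\in\sG$ and $B\in\sB$, the functor $G$ induces a natural map
\[
\theta_B\colon B(\Sigma X)=\pi_1(\Map_\sA(FX,B),0)\arr T(X,B).
\]
It is also induced by the comparison map from $G$ of the free loop object of $B$ in $\sA$ to $LGB$. That is a morphism under $B$, so $\theta_B$ is $\pi_0B$-linear.

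Apply $G$ to the pullback square that defines $P_B$. We obtain representatives of \eqref{eq:cospan} in $\sC$, a map $i\colon P\arr Q$, and a map from the Mayer--Vietoris sequence in $\sA$ to the one in $\sC$. Under \eqref{eq:KQ} and its analog in $\sA$, the map $i\colon K_P\arr K_Q$ corresponds to the restriction
\[
\theta_{B[\eps]}\colon\eps\cdot B(\Sigma X)\arr T'(X,B).
\]
This restriction is thus an isomorphism, by Proposition \ref{prop:pullback}. Linearity and naturality give $\theta_{B[\eps]}(\eps x)=\eps\,\theta_B(x)$. By Proposition \ref{prop:epsilon}, $\theta_B$ is an isomorphism.

Now take any pullback square in $\sB$. The five lemma, applied to the two Mayer--Vietoris sequences for each $X\in\sG$, shows that $G$ preserves it. The functor $G$ also preserves the terminal object. Since $\ho G$ is full, every cospan in the essential image of $G$ is equivalent to the image of a cospan in $\sB$. Hence the essential image is closed under finite limits. As $\ho G$ is fully faithful, (Q1) shows that $G$ is an equivalence onto its essential image.
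\end{proof}

\appendix
\section{Free homotopy classes and diagrams on posets}

The first lemma is a version of a theorem of Matumoto, Minami and Sugawara \cite{MMS}.

\begin{lemma}\label{lem:whitehead}
Let $Y'\arr Y$ be a map of spaces. Suppose that $[K,Y']\arr[K,Y]$ is bijective whenever $K$ is a point, a sphere of positive dimension, or a wedge of circles. Then the map is an equivalence.
\end{lemma}

\begin{proof}
The map is bijective on components, so we may take both spaces to be connected and based. A sphere in $Y'$ that becomes null in $Y$ is freely null, and hence null. So the map is injective on homotopy groups. A wedge of circles that generates $\pi_1Y$ lifts up to free homotopy. So the image of $\pi_1Y'$ contains a conjugate of $\pi_1Y$, and the map is onto on $\pi_1$. For $k\ge2$, the image of $\pi_kY'$ is then invariant under $\pi_1Y$ and meets every orbit, so it is all of $\pi_kY$.
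\end{proof}

\begin{lemma}\label{lem:diagram}
Let $I$ be a poset and let $Y\colon I\arr\sC$ be a diagram.
\begin{itemize}
\item[(i)] Let $u_a\colon Y_a\arr Z_a$ be maps such that $\Map^{Y_a/}(Z_a,Z_b)$ is contractible for all $a\le b$. Then the $u_a$ are the components of a map of diagrams $Y\arr Z$.
\item[(ii)] Let $Y\arr Z$ and $Y\arr Z'$ be maps of diagrams such that $\Map^{Y_a/}(Z_a,Z'_b)$ is contractible for all $a\le b$. Then $\Map^{Y/}(Z,Z')$ is contractible.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), form $I\times_\sC\Ar(\sC)$ using $Y$ and the source functor, and consider the subcategory spanned by the pairs $(a,u_a)$. The space of maps from $(a,u_a)$ to $(b,u_b)$ is $\Map^{Y_a/}(Z_a,Z_b)$ if $a\le b$, and is empty otherwise. So the projection from this subcategory to $I$ is an equivalence. An inverse gives the required map of diagrams.

For (ii), a space of natural transformations is a limit, over the twisted arrow category of $I$, of mapping spaces in $\sC$ \cite[\S5]{GHN}. Taking fibers expresses $\Map^{Y/}(Z,Z')$ as a limit of the contractible spaces in the statement.
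\end{proof}

\end{document}
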